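\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\floatname{algorithm}{Pseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\sites}{\mathbb{F}}
\newcommand{\clients}{\mathbb{C}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\cost}{\mathit{cost}}
\newcommand{\LOT}{\mbox{\rm LOT}}

\title{Optimal LP-rounding Algorithms for\\
Fault-Tolerant Facility Placement and Location}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Fault-Tolerant Facility Placement problem (FTFP), facilities are built
at given sites of a metric space, and each client $j$ must be connected to
$r_j$ different facilities. The objective is the total price of the facilities
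plus the total length of the connections. In the Fault-Tolerant Facility
Location problem (FTFL), a site can hold only one facility. Both problems
contain Uncapacitated Facility Location (UFL), so unless $\mathsf P=\mathsf{NP}$
neither can be approximated with a ratio below $\alpha\approx1.463$, the root
of $\alpha=1+2e^{-\alpha}$.

We give a randomized $\alpha$-approximation algorithm and a deterministic
$(\alpha+\varepsilon)$-approximation algorithm for both problems, with
arbitrary demands. The best previous ratios were $1.515$ for FTFP and $1.7245$
for FTFL. It follows that both natural linear programs have integrality gap
exactly $\alpha$. Our main technique, bundle lotteries, allows a set with less
than one unit of fractional opening to act as a cluster: either it opens a
facility, or it gives up a small part of its opening.
\end{abstract}

\noindent{\bf Keywords:} Facility Location, Fault Tolerance, Approximation
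Algorithms

\section{Introduction}

An instance of the \emph{Fault-Tolerant Facility Placement} problem (FTFP)
consists of a set $\sites$ of \emph{sites} and a set $\clients$ of
\emph{clients}, located in a metric space. Any number of facilities can be
built at a site $i$, at price $f_i\ge0$ each. A client $j$ has an integer
\emph{demand} $r_j\ge1$. It must be connected to $r_j$ different facilities,
and it pays the distance $d_{ij}$ for each one that it uses at site $i$. We
wish to minimize the total cost. Allowing at most one facility per site gives
the \emph{Fault-Tolerant Facility Location} problem (FTFL). With unit demands,
both problems become \emph{Uncapacitated Facility Location} (UFL).

For UFL, LP-rounding produced the ratios $3.16$~\cite{STA}, $1.736$~\cite{CS},
$1.582$~\cite{Svi} and $1.575$~\cite{BGS}. By combining it with dual fitting,
Byrka and Aardal~\cite{BA} reached $1.5$ and Li~\cite{Li} reached $1.488$.
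Throughout the paper,
\[
  \alpha=1.463055\ldots\quad\text{is the root of}\quad \alpha=1+2e^{-\alpha}.
\]
Guha and Khuller~\cite{GK} showed that ratios below $\alpha$ are intractable;
the assumption $\mathsf P\ne\mathsf{NP}$ suffices, as observed by Sviridenko
(see~\cite{Vygen}). The matching upper bound is very recent. Building on the
iterative rounding of Byrka et al.~\cite{BGH1}, OpenAI~\cite{OAI} obtained
ratio $1+2/e+\varepsilon$ for $k$-median, by a method that also yields
$\alpha+\varepsilon$ for UFL~\cite{BGH2}. Hajiaghayi, Mahdian and
Mirrokni~\cite{HMM} then removed the $\varepsilon$.

FTFL was introduced by Jain and Vazirani~\cite{JV}, and Guha, Meyerson and
Munagala~\cite{GMM} gave the first constant ratio. Swamy and Shmoys~\cite{SS}
lowered it to $2.076$, and Byrka, Srinivasan and Swamy~\cite{BSS} to $1.7245$.

The study of FTFP began with Xu and Shen~\cite{XS}. Yan and Chrobak~\cite{YC}
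reduced the problem to polynomially bounded demands and gave a
$1.575$-approximation algorithm. They also singled out the open question of
whether FTFL can be approximated as well as UFL. Rybicki and Byrka~\cite{RB}
improved the ratio for FTFP to $1.515$, with smaller ratios when all demands
are at least $2$. To our knowledge, $1.515$ and $1.7245$ are the best bounds
known for the two problems with arbitrary demands.

\smallskip
Our main result is an LP-rounding algorithm with ratio $\alpha$ for both FTFP
and FTFL (Theorem~\ref{thm:main}). This ratio is optimal, and it answers the
question above in the affirmative. We cannot simply extend the recent
algorithms for UFL. They round without increasing the expected facility cost
and lose a factor $1+2/e$ in the connection cost, and in
Section~\ref{sec:final} we show that no such rounding exists for non-uniform
demands.

We start instead from clustering, in the form used in~\cite{CS,BA}: scale the
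fractional solution, repeatedly choose a small set with one unit of opening,
and open one facility in it. With scaling factor $\alpha$, the usual analysis
fails for clients that have a little less than one unit very close by, since
this opening may be scattered among many clusters. In
Section~\ref{sec:lottery} we let such a light set act as a cluster in a
\emph{lottery}. If it wins, it opens a facility and is removed. If it loses,
its opening shrinks slightly, so that all expectations are preserved. Nothing
ever shrinks by more than one eighth, and the scaling leaves enough room for
this loss. In Section~\ref{sec:cost} we prove that the result has expected
cost at most $\alpha$ times the LP value, although it may use a site more than
once. In Section~\ref{sec:alg} we remove the repetitions at no cost.

Several ingredients come from earlier work. The order in which we choose sets,
and the idea of Lemma~\ref{lem:cond}, are due to Byrka and Aardal~\cite{BA}
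(see also~\cite{Li,YC}). Analyzing a client through its distance profile goes
back to~\cite{Svi,Li}, and the lotteries can be viewed as a local version of
Li's random scaling. Poisson estimates for higher demands appear in~\cite{RB},
and our treatment of nearly integral connections follows~\cite{BSS}. Following
each client by a potential, while facilities are opened and deleted one at a
time, is the approach of~\cite{BGH1,OAI,HMM}, but we use none of their
inequalities. The exchanges in Section~\ref{sec:alg} are a form of dependent
rounding~\cite{Sri}.

\section{The LP Formulation}\label{sec:lp}

With $y_i$ counting the facilities at site $i$, and $x_{ij}$ the connections
from $j$ to that site, the relaxation of FTFP is
\begin{equation}\label{eq:lp}
\begin{aligned}
\text{minimize}\quad & \textstyle\sum_i f_iy_i+\sum_{i,j}d_{ij}x_{ij}\\
\text{subject to}\quad & \textstyle\sum_i x_{ij}\ge r_j &&\forall j\in\clients\\
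& 0\le x_{ij}\le y_i &&\forall i\in\sites,\ j\in\clients.
\end{aligned}
\end{equation}
For FTFL we add the constraints $y_i\le1$. We fix an optimal solution
$(x^*,y^*)$ and write $F^*=\sum_if_iy^*_i$, $C^*_j=\sum_id_{ij}x^*_{ij}$ and
$\LP^*=F^*+\sum_jC_j^*$.

Let $B(j,t)$ be the set of sites within distance $t$ of $j$, and let
$u_+=\max\{u,0\}$. If we open a multiset $S$ of sites and connect every client
to its nearest facilities, the cost is
\begin{equation}\label{eq:cost}
 \cost(S)=\sum_{i\in S}f_i+\sum_{j\in\clients}\int_0^\infty
      \bigl(r_j-|S\cap B(j,t)|\bigr)_+\,dt ,
\end{equation}
where elements are counted with multiplicity. This is finite exactly when all
demands can be met.

\paragraph{Poisson shortfall.}
Let $\Po(x)$ be a Poisson variable with mean $x$. For an integer $k$ put
\[
  \phi_k(x)=\Exp\,(k-\Po(x))_+=e^{-x}\sum_{0\le i<k}(k-i)\frac{x^i}{i!}.
\]
The function $\phi_k$ is convex, with derivative
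$-\Pr[\Po(x)<k]\in[-1,0]$. Moreover, $\phi_k(kx)/k$ is nonincreasing in
$k\ge1$. Indeed, it equals $\Exp(1-\bar X_k)_+$, where $\bar X_k$ is the average
of $k$ independent copies of $\Po(x)$. As $\bar X_{k+1}$ is an average of $k+1$
variables distributed like $\bar X_k$, Jensen's inequality applies.

\section{Reduction to FTFL}\label{sec:reduction}

We use the demand reduction of Yan and Chrobak~\cite[Lemma~1 and Theorem~2]{YC}.
Given an FTFP instance $\mathcal I$, it computes in polynomial time an integral
partial solution $\hat S$ and an FTFP instance $\dot{\mathcal I}$ with
polynomially bounded demands. Adding $\hat S$ to any solution of
$\dot{\mathcal I}$ gives a solution of $\mathcal I$, and the cost of $\hat S$
plus $\LP^*(\dot{\mathcal I})$ is at most $\LP^*(\mathcal I)$.

\begin{lemma}[\cite{YC}]\label{lem:reduction}
If solutions of (expected) cost at most $\rho\cdot\LP^*$ can be computed in
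polynomial time for FTFL, where $\rho\ge1$, then the same is true for FTFP.
\end{lemma}

\begin{proof}
Let $R$ be the largest demand in $\dot{\mathcal I}$. This instance has an
optimal fractional solution with all $y_i\le R$. Replace each site by $R$
copies and divide its variables equally among them. We obtain an FTFL instance
with LP value at most $\LP^*(\dot{\mathcal I})$. Solve it and add $\hat S$.
\end{proof}

From now on we consider FTFL, so $x^*_{ij}\le y^*_i\le1$.

\section{Bundle Lotteries}\label{sec:lottery}

We use the constants $\Gamma=21/16$ and $\ell=8/7$. Note that
$\Gamma\ell=3/2$.

\paragraph{Points and ages.}
Let $z_i=\min\{1,\alpha y_i^*\}$. We represent site $i$ by the interval
$[0,z_i)$, whose elements are \emph{points} located at $i$. Every set of points
that we consider is a finite union of half-open intervals. Its \emph{size}
$|X|$ is its total length.

Each point has an \emph{age}, initially $0$. Define $\zeta_0=1$,
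$\omega_0=\Gamma$, and
\begin{equation}\label{eq:ages}
 \zeta_{k+1}=\zeta_k-\frac{\omega_k-\zeta_k}{99},\qquad
 \omega_{k+1}=\max\Bigl\{\frac{181}{182}\,\omega_k,\ \zeta_{k+1}\Bigr\}.
\end{equation}
A set of points of age $k$ and size $s$ has \emph{mass} $\zeta_ks$ and
\emph{weight} $\omega_ks$. Points will be removed as the algorithm runs, and
$m(X)$ and $w(X)$ denote the total mass and weight of the points of $X$ that
remain. The mass is the current fractional opening. The weight is an inflated
version of it, used to form clusters. The next lemma is proved in
Appendix~\ref{app:ages}.

\begin{lemma}\label{lem:ages}
The sequences $(\zeta_k)$ and $(\omega_k)$ are nonincreasing and satisfy
$1/\ell\le\zeta_k\le\omega_k\le\Gamma\zeta_k$. For $k\ge73$ they are constant
and equal to each other.
\end{lemma}

\paragraph{Bundles.}
A \emph{bundle} is a set $K$ of remaining points, of weight $W=w(K)\ge1$,
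together with a \emph{center}. It carries the probability distribution
$p_K(X)=w(X\cap K)/W$. Let $M_K$ be the largest distance from the center to a
point of $K$, and let $A_K$ be the average distance under $p_K$. The \emph{key}
of $K$ is $M_K+A_K$. There are two kinds of bundles.
\begin{itemize}
\item A \emph{site bundle} consists of all points of a site whose weight
exceeds $1$. It is centered at that site, so its key is $0$. Its
\emph{winning probability} is
\[
  \pi=\frac{W-m(K)}{W-m(K)+99\,(1-m(K))}.
\]
In particular, $\pi=1$ if $z_i=1$.
\item The \emph{client bundle} of $j$ is centered at $j$ and has weight exactly
$1$. To form it, scan the sites in order of distance from $j$, breaking ties
in a fixed way. Take all remaining points of each site, except that at the last
site we take only as many as are needed. Its winning probability is
$\pi=1/100$.
\end{itemize}
In a \emph{lottery} on $K$, the bundle wins with probability $\pi$. We then
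append the current distribution $p_K$ to a list $\mathcal L$ and remove all
points of $K$. Otherwise $K$ loses, and the age of each of its points increases
by $1$. The whole process is given in Pseudocode~\ref{alg:lot}.

\begin{algorithm}[ht]
\caption{Bundle Lotteries}\label{alg:lot}
\begin{algorithmic}[1]
\For{each site $i$}\Comment{Phase 1}
  \While{the weight of $i$ exceeds $1$}
    \State run a lottery on the site bundle of $i$
  \EndWhile
\EndFor
\While{the total remaining weight is at least $1$}\Comment{Phase 2}
  \State run a lottery on a client bundle with the smallest key
\EndWhile
\State append the \emph{leftover distribution} to $\mathcal L$ and remove all
       points\Comment{Phase 3}
\end{algorithmic}
\end{algorithm}

The leftover distribution gives probability $m(X)$ to each set $X$ of remaining
points. It gives the rest of the probability to a \emph{null site}, which has
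price $0$ and lies in no ball $B(j,t)$.

We \emph{draw} one point from each distribution in $\mathcal L$,
independently. The multiset of the sites of these points is the
\emph{provisional solution}. The draws have no influence on the lotteries, so
in the analysis we may make each draw as soon as its distribution is listed.

\paragraph{Example.}
Suppose that three sites with $z_i=1/3$ are at distance $0$ from a client. Each
has weight $7/16$. The client's bundle takes two of them, and an interval of
size $2/21$ from the third. It has weight $1$ but mass only $16/21$. If it
wins, one facility is drawn from it. If it loses, its mass drops by
$\frac1{99}\cdot\frac5{21}$. On average, the drawn facility and the remaining
mass add up to $16/21$.

\paragraph{Correctness.}
The analysis rests on the following properties. In the first three, $K$ is the
bundle of a lottery, $X\subseteq K$, and $m'(X)$ and $w'(X)$ are the values
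after a loss.
\begin{description}
\item[(FA)] \emph{Fairness.} $\pi\,p_K(X)+(1-\pi)\,m'(X)=m(X)$, and
$m(X)\le p_K(X)\le w(X)$.
\item[(SZ)] \emph{Size.} $|K|\le\ell$.
\item[(LO)] \emph{Losses.} $w'(X)\ge w(X)-W p_K(X)/182$, and
$(1-\pi)\,e^{m(X)-m'(X)}\le2^{-W/91}$.
\item[(OV)] \emph{Overlaps.} Each site has total probability at most $1$ in
the distributions of $\mathcal L$. Each distribution contains at most one site
that also occurs in a later one.
\end{description}

\begin{lemma}\label{lem:props}
Pseudocode~\ref{alg:lot} has Properties (FA), (SZ), (LO) and (OV). It runs
$O(|\sites|)$ lotteries in expectation.
\end{lemma}

\begin{proof}
By~\eqref{eq:ages}, $m(X)-m'(X)=(w(X)-m(X))/99$. For a client bundle we have
$p_K(X)=w(X)$, and (FA) follows. In a site bundle all points have the same age,
so it is enough to check (FA) for $X=K$. There it follows from the choice of
$\pi$ and from $m(K)\le1\le W$.

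A site bundle has size at most $1$, and a client bundle has size at most $\ell$
because $\omega_k\ge1/\ell$. This is (SZ).

The first part of (LO) is immediate from~\eqref{eq:ages}. For both kinds of
bundles we have $1\le W\le\Gamma$ and $\pi/(1-\pi)\ge W/99$. Thus
\[
 -\ln(1-\pi)\ge W\Bigl(\frac1{99}-\frac{\Gamma}{2\cdot99^2}\Bigr)>0.010034\,W .
\]
By Lemma~\ref{lem:ages}, $m(X)-m'(X)\le\frac{5}{21}\cdot\frac W{99}<0.002406\,W$.
The second part follows because $(\ln2)/91<0.007618$.

A site that wins in Phase~1 occurs in only one distribution. Every other site
has weight at most $1$ when Phase~2 starts. Weights never grow, and a point is
removed when it is listed, so the total probability of such a site is at most
$1$. After a client bundle wins, only the last of its sites can have points
left. This proves (OV).

Finally, every lottery is won with probability at least $1/100$, and every win
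removes weight at least $1$, out of a total of at most $\Gamma|\sites|$.
\end{proof}

A \emph{step} is either a lottery, including the draw if it is won, or
Phase~3. We now show that a step is at least as good as Poisson sampling.

\begin{lemma}\label{lem:poisson}
Fix the state before a step, a set $X$ of points, and an integer $k$. Let $I$
indicate that the step draws a point of $X$, and let $m^+(X)$ be the mass of
$X$ after the step. Then
\[
  \Exp[I+m^+(X)]=m(X)\qquad\text{and}\qquad
  \Exp\bigl[\phi_{k-I}(m^+(X))\bigr]\le\phi_k(m(X)).
\]
\end{lemma}

\begin{proof}
We treat Phase~3 as a lottery with $\pi=1$ on the set $K$ of all remaining
points. The equation is (FA).

Let $x=m(X\cap K)$ and $x'=m'(X\cap K)\le x$. Let $Y=I$ if $K$ wins, and let
$Y=\Po(x')$ if it loses. Then $\Exp Y=x$. The function
$\psi(u)=\phi_{k-u}(m(X\setminus K))$ is convex on the nonnegative integers,
and the inequality to be proved is $\Exp\,\psi(Y)\le\Exp\,\psi(\Po(x))$. Since
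the means agree, we may subtract an affine function and assume that
$\psi(0)=\psi(1)=0$. Then $\psi$ is nonnegative and nondecreasing, so
$\Exp\,\psi(Y)=(1-\pi)\Exp\,\psi(\Po(x'))\le\Exp\,\psi(\Po(x))$.
\end{proof}

\section{The Cost of the Provisional Solution}\label{sec:cost}

By the equation in Lemma~\ref{lem:poisson}, the expected number of facilities
drawn at site $i$ is $z_i$. Hence the expected facility cost is at most
$\alpha F^*$. In the rest of this section we fix a client $j$ and show that
its expected connection cost is at most $\alpha C_j^*$.

Let $O_j=\{i:\alpha x^*_{ij}\ge1\}$. Each site in $O_j$ has $z_i=1$, so it wins
in Phase~1. We connect $j$ to these sites, at cost at most
$\alpha\sum_{i\in O_j}d_{ij}x^*_{ij}$. The residual demand is $r=r_j-|O_j|$,
and we may assume that $r\ge1$.

The intervals $[0,\alpha x^*_{ij})$ at the sites $i\notin O_j$ have total size
at least $\alpha r$. Choose a subset $N$ of their union, of size exactly
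$\alpha r$. We call it the \emph{neighborhood} of $j$. Let $N_t$ be the part of
$N$ within distance $t$ of $j$, and let $q(t)=|N_t|$. These sets do not change
over time. It is sufficient to serve the residual demand, without using $O_j$,
at expected cost at most
\begin{equation}\label{eq:budget}
   U=\int_0^\infty(\alpha r-q(t))\,dt\ \le\ \alpha\sum_{i\notin O_j}d_{ij}x^*_{ij}.
\end{equation}

\paragraph{Nominal distances.}
Write $d_j(\cdot)$ for the distance from $j$. Consider a bundle $K$ that meets
$N$. Let $a$ be the smallest value of $d_j$ on $K\cap N$, and put
\[
  E=\int_{K\cap N}(d_j-a)\,dp_K,\qquad
  b(K)=a+M_K+\min\{M_K,\ A_K+E\}.
\]

\begin{lemma}\label{lem:cond}
If $X\subseteq K\cap N$ and $p_K(X)<1$, then the average of $d_j$ over
$K\setminus X$, with respect to $p_K$, is at most $b(K)$.
\end{lemma}

\begin{proof}
Let $c$ be the center of $K$, let $\Delta=d_j(c)\le a+M_K$, and let $x=p_K(X)$.
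Let $A'\le M_K$ be the average distance from $c$ over $K\setminus X$. The
average in the lemma is at most $\Delta+A'$, and so at most $a+2M_K$.

By the triangle inequality, the integral $J$ of the distance from $c$ over $X$
is at least $x(\Delta-a)-E$. Since $A_K=J+(1-x)A'$, we get
\[
  A'=A_K-J+xA'\le A_K+x(a+M_K-\Delta)+E\le A_K+(a+M_K-\Delta)+E .
\]
Thus $\Delta+A'\le a+M_K+A_K+E$ as well.
\end{proof}

We give each drawn facility a \emph{nominal distance}. Suppose that it is drawn
from a bundle $K$ that meets $N$. If the drawn point lies in $N_{b(K)}$, the
nominal distance is the true distance from $j$, and otherwise it is $b(K)$. A
point of $N$ drawn in Phase~3 also gets its true distance. All other
facilities, including those in $O_j$, get nominal distance $\infty$.

Let $n_t$ be the number of facilities drawn so far with nominal distance at
most $t$. The \emph{nominal cost} is the final value of
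$\int_0^\infty(r-n_t)_+\,dt$, that is, the sum of the $r$ smallest nominal
distances.

\begin{lemma}\label{lem:nominal}
Given the outcomes of all lotteries, the expected cost of serving the residual
demand is at most the expected nominal cost.
\end{lemma}

\begin{proof}
Given the outcomes, the draws are independent. For each bundle $K$ that meets
$N$, reveal the drawn point if it lies in $N_{b(K)}$, and otherwise reveal only
that it does not. Reveal all other draws. This fixes the nominal distances. By
Lemma~\ref{lem:cond} with $X=K\cap N_{b(K)}$, the conditional expected distance
of each facility is at most its nominal distance. Connect $j$ to the $r$
facilities with the smallest nominal distances.
\end{proof}

Every draw from $N_t$ increases $n_t$. So, by Lemma~\ref{lem:poisson},
\begin{equation}\label{eq:super}
  \phi_{r-n_t}(m(N_t))\ \text{ is a supermartingale with initial value }\
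  \phi_r(q(t)).
\end{equation}
Its final value is $(r-n_t)_+$. All our supermartingales are nonnegative and
the process ends almost surely, so their expected final values are at most
their initial values.

\paragraph{The core.}
For large $t$ we need more than~\eqref{eq:super}. Let
$D=\min\{t:q(t)\ge r\ell\}$, and call $N_D$ the \emph{core} of $j$. A
\emph{core win} is a win by a bundle that meets the core. Define
\[
 V_t=w(N_t),\qquad
 T=\Gamma\int_D^\infty(\alpha r-q(t))\,dt,\qquad
 \beta(V)=\begin{cases}2-V&\text{if }V<1,\\ 0&\text{if }V\ge1.\end{cases}
\]

\begin{lemma}\label{lem:core}
There are at least $r$ core wins. Consider a lottery on a bundle $K$ that meets
the core, at a time when fewer than $r$ core wins have occurred, and let
$p_t=p_K(N_t)$. Then $b(K)\le5D$, and
\begin{equation}\label{eq:b}
   b(K)\le\int_0^D\bigl(\beta(V_t)+1-p_t\bigr)\,dt+T .
\end{equation}
\end{lemma}

\begin{proof}
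By (SZ), after at most $r-1$ core wins the remaining part of the core has size
at least $\ell$. So $V_D\ge1$, and Phase~2 cannot end.

At such a time, the client bundle of $j$ has weight at least $\min\{1,V_t\}$
within distance $t$ of $j$. Its largest distance is therefore at most
$\int_0^D\mathbf 1[V_t<1]\,dt$, and its average distance is at most
$\int_0^D(1-V_t)_+\,dt$. The key of $K$ is either $0$ or the smallest key of a
client bundle. Hence
\[
  M_K+A_K\le\int_0^D\beta(V_t)\,dt\le2D .
\]
As $a\le D$, this gives $b(K)\le a+2M_K\le5D$.

Next, $E=\int_a^\infty p_K(N\setminus N_t)\,dt$. The integrand is at most
$1-p_t$, and by (FA) it is also at most
$w(N\setminus N_t)\le\Gamma(\alpha r-q(t))$. Since $p_t=0$ for $t<a$, we obtain
$a+E\le\int_0^D(1-p_t)\,dt+T$. Adding the key proves~\eqref{eq:b}.
\end{proof}

\paragraph{Unit demand.}
The case $r=1$ is the tight one, and it is the reason for the lotteries. A loss
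lowers the weights near $j$, and so it worsens the bound~\eqref{eq:b} for
later bundles. The term $-p_t$ shows that the same lottery had a chance to
give $j$ a correspondingly closer facility. The following potential balances
these two effects.

\begin{lemma}\label{lem:one}
If $r=1$, then the expected nominal cost is at most $U$.
\end{lemma}

\begin{proof}
Define
\[
 g(V)=\begin{cases}3-V&\text{if }0\le V\le1,\\
                   2^{\,3-2V}&\text{if }1\le V\le3/2.\end{cases}
\]
This function is decreasing, and $1\le g(V)\le2^{3-2V}$ on its whole domain.
For $t<D$ we have $V_t\le\Gamma\ell=3/2$, so we can put
\[
  G=\int_0^Dg(V_t)\,dt+T,\qquad e_t=\mathbf 1[n_t=0]\,e^{-m(N_t)} .
\]
Note that $e_t$ is nonincreasing in $t$, and that for each $t$ it is the
supermartingale~\eqref{eq:super}. Let $\Phi=\int_0^Ge_t\,dt$ before the first
core win, and let $\Phi=\int_0^\infty e_t\,dt$ from then on. The final value of
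$\Phi$ is the nominal cost.

We claim that $\Phi$ is a supermartingale. This follows from~\eqref{eq:super}
after the first core win. It also follows for a lottery whose bundle misses
the core, because then $G$ does not change. So consider a lottery on a bundle
$K$ that meets the core, before the first core win. Let $b$ be the right-hand
side of~\eqref{eq:b}, let $G'\ge G$ be the value of $G$ after a loss, and let
$\chi=2^{W/91}-1$. We first show that
\begin{equation}\label{eq:drift}
   G'-G\le\chi\,(G-b).
\end{equation}
We compare the integrands at each $t<D$. The integrand of $G-b$ is
$g(V_t)-\beta(V_t)-1+p_t$. By (LO), a loss decreases $V_t$ by at most
$Wp_t/182$.

\smallskip\noindent\underline{Case 1}: $V_t<1$. The integrand of $G-b$ equals
$p_t$, and $g(V_t)$ increases by at most $Wp_t/182\le\chi p_t$.

\smallskip\noindent\underline{Case 2}: $V_t\ge1$. The integrand of $G-b$ equals
$g(V_t)-1+p_t$, which is at least $p_t\,g(V_t)$ because $g\ge1$. By convexity,
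$g(V_t)$ increases by at most $g(V_t)(2^{Wp_t/91}-1)\le\chi p_t\,g(V_t)$.

\smallskip
This proves~\eqref{eq:drift}, and also shows that $b\le G$. For $t<b$, the
expected new value of $e_t$ is at most $e_t$. For $t\ge b$, a win sets $e_t$ to
$0$. A loss multiplies $e_t$ by $e^{m(X)-m'(X)}$ with $X=K\cap N_t$, so by (LO)
the expected new value is at most $e_t/(1+\chi)$. The expected new value of
$\Phi$ is thus at most
\[
  \int_0^be_t\,dt+\frac1{1+\chi}\int_b^{G'}e_t\,dt\ \le\ \int_0^Ge_t\,dt .
\]
The last inequality holds because $e_t$ is nonincreasing in $t$ and
$G'-b\le(1+\chi)(G-b)$. This proves the claim.

Initially $V_t=\Gamma q(t)$ and $e_t=e^{-q(t)}\ge e^{-\alpha}$, so
\[
  \Phi\le\int_0^\infty\bigl(e^{-q(t)}-e^{-\alpha}\bigr)\,dt+e^{-\alpha}G .
\]
Comparing integrands with~\eqref{eq:budget}, it remains to check that
\begin{align}
 e^{-q}+e^{-\alpha}\bigl(g(\Gamma q)-1\bigr)&\le\alpha-q
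     &&\text{for }0\le q\le\ell,\label{eq:low}\\
 e^{-q}-e^{-\alpha}+\Gamma e^{-\alpha}(\alpha-q)&\le\alpha-q
     &&\text{for }\ell\le q\le\alpha.\label{eq:high}
\end{align}
The left side of~\eqref{eq:low} is convex on $[0,16/21]$ and on $[16/21,8/7]$,
so three values of $q$ suffice. For $q=0$ we have equality, by the definition
of $\alpha$. For $q=16/21$, the left side is less than $0.4668+0.2316$ and the
right side exceeds $0.701$. For $q=8/7$, the left side is less than $0.319$ and
the right side exceeds $0.320$. The left side of~\eqref{eq:high} is at most
$(e^{-\ell}+\Gamma e^{-\alpha})(\alpha-q)\le0.63\,(\alpha-q)$.
\end{proof}

\paragraph{Larger demands.}
For $r\ge2$ there is enough slack to use the worst-case shrinking. We need one
refinement when $r=2$. Let $D_1=\min\{t:q(t)\ge\ell\}$.

\begin{lemma}\label{lem:two}
If $r=2$ and $t\ge5D_1$, then at the end $\Exp(2-n_t)_+\le e^{1-q(t)/\ell}$.
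\end{lemma}

\begin{proof}
Call the first win by a bundle that meets $N_{D_1}$ \emph{special}. Until it
occurs, $N_{D_1}$ has weight at least $1$. So it does occur, its bundle has key
at most $2D_1$, and its facility has nominal distance at most $5D_1$. It
suffices to bound the probability that no other draw lies in $N_t$.

Let $Z$ indicate that no other draw so far lies in $N_t$, and let $s$ be the
remaining size of $N_t$. Consider the quantity that equals $Ze^{1-s/\ell}$
before the special win and $Ze^{-m(N_t)}$ afterwards. Its initial value is
$e^{1-q(t)/\ell}$, and its final value is $Z$. We check that it is a
supermartingale.

Before the special win, a loss does not change it. Any other win, by a bundle
$K$ with $p=p_K(N_t)$, decreases $s/\ell$ by at most $m(K\cap N_t)\le p$. So it
multiplies the expectation by at most $(1-p)e^{p}\le1$. The special win leaves
$m(N_t)\ge(s-\ell)/\ell$, by (SZ), so it does not increase the quantity. After
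that, Lemma~\ref{lem:poisson} applies.
\end{proof}

\begin{lemma}\label{lem:many}
If $r\ge2$, then the expected nominal cost is at most $U$.
\end{lemma}

\begin{proof}
Let $h(q)=e^{1-q/\ell}$ if $r=2$, and let $h=\phi_r$ otherwise. In both cases
$h$ is convex and decreasing. Let $\tau=h(\alpha r)$. We use the values below,
of which the last column is rounded down and the others are rounded up.
\[
\begin{array}{c|ccc|c}
 r & h((r-1)\ell) & h(r\ell) & \tau & r(\alpha-\ell)\\ \hline
 2 & 1     & 0.368 & 0.211 & 0.640\\
 3 & 1.036 & 0.511 & 0.266 & 0.960\\
 4 & 1.063 & 0.565 & 0.257 & 1.280\\
 5 &       & 0.606 & 0.243 & 1.600
\end{array}
\]

\smallskip\noindent\underline{Case 1}: $r\ge5$. By Lemma~\ref{lem:core}, at the
end $n_t\ge r$ for all $t\ge5D$. By~\eqref{eq:super}, the expected nominal cost
is at most
\[
  \int_0^{5D}\phi_r(q(t))\,dt\le\int_0^\infty\bigl(\phi_r(q(t))-\tau\bigr)dt+5\tau D.
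\]
For $t\ge D$ we use $\phi_r(q)-\tau\le\alpha r-q$. For $t<D$ we need
$\phi_r(q)+4\tau\le\alpha r-q$ when $q\le r\ell$. As $q+\phi_r(q)$ is
nondecreasing, it suffices to take $q=r\ell$. Since $\phi_r(rx)/r$ is
nonincreasing in $r$, we have
$\phi_r(r\ell)+4\tau\le\frac r5(0.606+4\cdot0.243)<r(\alpha-\ell)$.

\smallskip\noindent\underline{Case 2}: $r\in\{3,4\}$. Before the $r$-th core
win, (SZ) gives $V_t\ge q(t)/\ell-(r-1)$ for $t<D$. Hence
$\beta(V_t)\le1+\sigma(q(t))$, where $\sigma(q)=\min\{1,\,r-q/\ell\}$.
By~\eqref{eq:b}, each of the first $r$ core wins gives a facility with nominal
distance at most
\[
   b=\int_0^D\bigl(2+\sigma(q(t))\bigr)\,dt+T .
\]
So the expected nominal cost is at most
$\int_0^bh(q(t))\,dt\le\int_0^\infty(h(q(t))-\tau)\,dt+\tau b$. Comparing
integrands with~\eqref{eq:budget}, we need
\begin{align}
 h(q)+\tau\bigl(1+\sigma(q)\bigr)&\le\alpha r-q
    &&\text{for }0\le q\le r\ell,\label{eq:lowr}\\
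 h(q)-\tau+\Gamma\tau(\alpha r-q)&\le\alpha r-q
    &&\text{for }r\ell\le q\le\alpha r.\label{eq:highr}
\end{align}
For $r=2,3,4$, the table shows that
\[
 h((r-1)\ell)+2\tau\le r(\alpha-\ell)+\ell,\qquad
 h(r\ell)+\tau\le r(\alpha-\ell),\qquad
 h(r\ell)\le(1-\Gamma\tau)\,r(\alpha-\ell).
\]
By convexity, the first two of these give~\eqref{eq:lowr} on
$[(r-1)\ell,r\ell]$. The third gives~\eqref{eq:highr}, which is an equality at
$q=\alpha r$. For $r=3,4$, inequality~\eqref{eq:lowr} extends to all smaller
$q$, because there $\sigma=1$ and $q+\phi_r(q)$ is nondecreasing.

\smallskip\noindent\underline{Case 3}: $r=2$. We take $b$ as in Case~2, and note
that $b\ge D\ge D_1$. Using $e^{q/8}\ge1+q/8$, for all $q\ge0$ we have
\[
 \phi_2(q)-h(q)=e^{-q}\bigl(2+q-e^{1+q/8}\bigr)
   \le\tfrac23(q-1.07)e^{-q}\le\tfrac23e^{-2.07}<0.085 .
\]
Apply~\eqref{eq:super} for $t<5D_1$ and Lemma~\ref{lem:two} for $t\ge5D_1$. The
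expected nominal cost is at most
\[
  \int_0^{D_1}\bigl(\phi_2(q(t))+4\cdot0.085\bigr)\,dt
  +\int_{D_1}^\infty\bigl(h(q(t))-\tau\bigr)\,dt+\tau(b-D_1).
\]
For $t\ge D_1$ we have $q(t)\ge\ell$, and the required inequalities
are~\eqref{eq:lowr} and~\eqref{eq:highr}, in the ranges verified above. For
$t<D_1$ we need $\phi_2(q)+0.34+2\tau\le2\alpha-q$ when $q\le\ell$. Again it
suffices to take $q=\ell$. Then the left side is at most
$1.003+0.34+0.422=1.765$, and the right side exceeds $1.78$.
\end{proof}

We combine~\eqref{eq:budget} with Lemmas~\ref{lem:nominal}, \ref{lem:one}
and~\ref{lem:many}, sum over the clients, and add the facility cost. This gives
the result of this section.

\begin{theorem}\label{thm:provisional}
The provisional solution $S$ satisfies $\Exp[\cost(S)]\le\alpha\cdot\LP^*$.
\end{theorem}

\section{Algorithm~\LOT\ with Ratio $1.463$}\label{sec:alg}

The provisional solution may contain a site more than once. We now modify the
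list $\mathcal L$, before making the draws, so that this cannot happen. We view
its members as distributions on sites, and we call a site \emph{shared} if it
occurs in at least two of them.

\paragraph{Algorithm \LOT.}
Solve the LP and run Pseudocode~\ref{alg:lot}. While there is a shared site,
perform the \emph{exchange} described below. Then draw one site from each
distribution, independently, open the non-null sites drawn, and connect each
client $j$ to its $r_j$ nearest open facilities.

For an exchange, choose a shared site $i$ whose last occurrence in $\mathcal L$
is as early as possible. Consider any earlier distribution $P$ that contains
$i$. No other site of $P$ is shared. Indeed, by (OV) such a site does not occur
after $P$, so if it were shared then its last occurrence would precede that of
$i$. To \emph{simplify} $P$, sample a site $u$ from $P$ conditioned on not
being $i$, and move all the probability of the sites other than $i$ to $u$.
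This does not change the law of the eventual draw.

Let $P$ and $P'$ be the first two distributions that contain $i$, with
probabilities $p$ and $p'$. By (OV) we have $p+p'\le1$. Simplify $P$, and let
$u$ be its other site.

\smallskip\noindent\underline{Case 1}: $P'$ is not the last occurrence of $i$.
Simplify $P'$ too, and let $v$ be its other site. With probability $p/(p+p')$,
concentrate $P'$ on $v$, and let $P$ give probability $p+p'$ to $i$ and the
rest to $u$. Otherwise, concentrate $P$ on $u$, and let $P'$ give probability
$p+p'$ to $i$ and the rest to $v$.

\smallskip\noindent\underline{Case 2}: $P'$ is the last occurrence of $i$. With
probability $p/(1-p')$, concentrate $P$ on $i$ and replace $i$ by $u$ in $P'$.
Otherwise, concentrate $P$ on $u$ and leave $P'$ unchanged.

\paragraph{Analysis.}
In both cases, the shared sites other than $i$ keep their probabilities, no
site becomes shared, and the total probability of $i$ remains at most $1$. So
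(OV) is preserved. Each exchange decreases the number of occurrences of shared
sites. After polynomially many exchanges no site is shared, and the drawn sites
are then distinct.

\begin{lemma}\label{lem:exchange}
An exchange does not increase the expected cost of drawing independently from
the distributions in $\mathcal L$.
\end{lemma}

\begin{proof}
In Case~2, let $v$ be a sample from $P'$ conditioned on not being $i$. In both
cases, after the exchange the two distributions yield the pair $\{i,v\}$ with
probability $p$, the pair $\{u,i\}$ with probability $p'$, and the pair
$\{u,v\}$ otherwise. Compare this with independent draws from $P$ and $P'$. The
pairs $\{i,v\}$ and $\{u,i\}$ have each gained probability $pp'$, and the pairs
$\{i,i\}$ and $\{u,v\}$ have each lost $pp'$. The other draws are independent
of these two. So it is enough to show that, for every multiset $S$,
\[
  \cost(S+i+v)+\cost(S+u+i)\le\cost(S+i+i)+\cost(S+u+v).
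\]
The facility costs on the two sides are equal. By~\eqref{eq:cost}, the
connection cost is an integral of convex functions $\psi$ of the number of
facilities in a ball. Let $I,J,J'\in\{0,1\}$ indicate whether $i,u,v$ lie in
this ball. The numbers $I+J$ and $I+J'$ lie between $2I$ and $J+J'$, and they
have the same sum. Hence $\psi(I+J)+\psi(I+J')\le\psi(2I)+\psi(J+J')$.
\end{proof}

\begin{theorem}\label{thm:main}
For each of FTFP and FTFL, there is a randomized algorithm that runs in
expected polynomial time and returns a feasible solution of expected cost at
most $\alpha\cdot\LP^*$. There is also a deterministic algorithm that, given
$\varepsilon>0$, returns a solution of cost at most
$(\alpha+\varepsilon)\cdot\LP^*$ in time polynomial in the input size and
$1/\varepsilon$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:provisional} and Lemma~\ref{lem:exchange}, Algorithm~\LOT\
opens a set of distinct sites with expected cost at most $\alpha\cdot\LP^*$. In
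particular the cost is finite, so the solution is feasible for FTFL. The
numbers of lotteries and exchanges are polynomial in expectation.
Appendix~\ref{app:impl} handles the arithmetic with $\alpha$ and the
derandomization. The statements for FTFP follow from
Lemma~\ref{lem:reduction}.
\end{proof}

UFL is a special case of both problems. Its LP has integrality gap at least
$\alpha$, as shown by the instances of Guha and Khuller~\cite{GK} (see
also~\cite{HMM}). Together with the hardness result of~\cite{GK,Vygen}, this
shows that Theorem~\ref{thm:main} is tight.

\begin{corollary}
The LP relaxations of FTFP and FTFL have integrality gap exactly $\alpha$. If
$\mathsf P\ne\mathsf{NP}$, then for each of the two problems the infimum of the
ratios of deterministic polynomial-time algorithms is $\alpha$.
\end{corollary}

\section{Final Comments}\label{sec:final}

We have shown that fault tolerance does not change the approximability of
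facility location. With unit demands, our argument is also a new proof of the
ratio $\alpha$ for UFL.

It is essential that we scale the solution before rounding. For UFL, one can
preserve the expected openings and lose only a factor $1+2/e$ in the connection
cost~\cite{OAI,HMM}. With non-uniform demands, no factor below $2$ is possible.
Take a star with $n$ leaves and unit edges. Put a site with $y_i=1-\delta$ at
each leaf, and a site with $y_i=\delta$ at the center, where $n\delta$ is an
integer. Each leaf has a client with demand $1$ and fractional connection cost
$\delta$. The center has a client with demand $n(1-\delta)$.

Suppose that a rounding opens $L$ facilities at the leaves and $Y$ at the
center, with $\Exp L\le n(1-\delta)$ and $\Exp Y\le\delta$. Feasibility requires
$n-L\le n\delta+Y$. Therefore
\[
  \Exp\bigl[(n-L)\,\mathbf 1[Y=0]\bigr]\ge n\delta-n\delta^2-\delta .
\]
When $Y=0$, at least $n-L$ leaf clients pay $2$. The leaf clients thus lose a
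factor of at least $2(1-\delta-1/n)$. It would be interesting to determine the
best connection factor when the openings may grow only by a factor
$\gamma\in[1,\alpha)$.

\appendix

\section{Proof of Lemma~\ref{lem:ages}}\label{app:ages}

Let $u_k=1-\zeta_k/\omega_k$, so that $u_0=5/21$. From~\eqref{eq:ages},
\[
  u_{k+1}=\max\Bigl\{0,\ \lambda u_k-\frac1{181}\Bigr\},
  \qquad\text{where }\lambda=\frac{100}{99}\cdot\frac{182}{181}.
\]
The affine map in this formula has the fixed point $99/281>u_0$. Hence
\[
  u_k=\max\Bigl\{0,\ \frac{99}{281}-\frac{674}{5901}\,\lambda^k\Bigr\}.
\]
Thus $0\le u_k\le5/21$, which means that $\zeta_k\le\omega_k\le\Gamma\zeta_k$.
By~\eqref{eq:ages}, both sequences are then nonincreasing.

Since $\ln\lambda>\frac1{100}+\frac1{182}$, we have
$\lambda^{73}>e^{1.13}>3.09>2079/674$. So $u_k=0$ for $k\ge73$, and from then on
both sequences are constant. Finally, as $73/181<\ln(3/2)$,
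\[
  \zeta_k\ge\zeta_{73}=\omega_{73}\ge\frac{21}{16}\Bigl(\frac{181}{182}\Bigr)^{73}
  \ge\frac{21}{16}\,e^{-73/181}>\frac{21}{16}\cdot\frac23=\frac1\ell .
\]

\section{Arithmetic and Derandomization}\label{app:impl}

\paragraph{Exact arithmetic.}
We store the remaining points as intervals of constant age. Each lottery
creates at most one new endpoint. It is determined by a linear equation whose
coefficients come from the finite set of rationals $\omega_k$. So all
endpoints, masses, weights and keys have the form $a+b\alpha$, where $a$ and $b$
are rationals of bit length polynomial in the input size and the number of
lotteries. This number has geometric tails. Every probability that we use is a
quotient of two numbers of this form, and it can be sampled by comparing it
with successive random bits. So we only need to determine signs of numbers
$a+b\alpha$.

We use a special case of the Main Theorem of Nesterenko and
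Waldschmidt~\cite{NW}. For every real $\theta\ne0$ there is a constant $C$ such
that $|e^\theta-\eta|+|\theta-\xi|\ge\exp(-C\log^2H)$ whenever $\xi$ and $\eta$
are rationals whose numerators and denominators have absolute value at most
$H\ge3$. Take $\theta=\alpha$, $\xi\in[1.4,1.5]$ and $\eta=2/(\xi-1)$. Since
$e^\alpha=2/(\alpha-1)$, we obtain $|\alpha-\xi|\ge\exp(-O(\log^2H))$. Thus
polynomially many digits of $\alpha$ determine each sign.

\paragraph{Derandomization.}
If $\LP^*=0$, we open the support of $y^*$. So assume that $\LP^*>0$. The bounds
in Section~\ref{sec:cost} come from explicit supermartingales:
\begin{itemize}
\item for the facility cost, the price of the drawn facilities plus
$\sum_if_i\,m(i)$, where $m(i)$ is the mass of site $i$;
\item for a client with $r=1$, the potential $\Phi$;
\item for a client with $r\ge2$, the integral of~\eqref{eq:super} over
$[0,5D]$ or $[0,b]$, according to the case in Lemma~\ref{lem:many}. When $r=2$
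and $t\ge5D_1$, the integrand is replaced by the quantity in
Lemma~\ref{lem:two}.
\end{itemize}
Add these up, include the cost of the connections to the sets $O_j$, and
average over the draws from the distributions listed so far. The result $\Psi$
depends only on the outcomes of the lotteries. It is a supermartingale, and its
initial value is at most $\alpha\cdot\LP^*$. By Lemma~\ref{lem:nominal}, its
final value bounds the expected cost of the provisional solution. The
integrands are step functions of $t$, and each $n_t$ is a sum of independent
indicators. So $\Psi$ can be evaluated to polynomially many bits by dynamic
programming.

Let $k$ be the number of lotteries so far, let $w$ be the total remaining
weight, and let $\delta=\varepsilon\cdot\LP^*/(400\,\Gamma|\sites|)$. Each
lottery decreases $w$ by at least $1/100$ in expectation. So it decreases
\[
  \Psi+\delta\,(k+200w)
\]
by at least $\delta$ in expectation. Evaluating this quantity with error at
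most $\delta/2$, we can choose an outcome of positive probability for which it
does not increase. It therefore never exceeds
$(\alpha+\varepsilon/2)\cdot\LP^*$. This bounds the final value of $\Psi$, and
for $\varepsilon\le1$ it shows that $k=O(|\sites|/\varepsilon)$.

The expected cost of independent draws from a given list can be evaluated in
the same way, using~\eqref{eq:cost}. We make each random choice in the
exchanges and in the final draws so as to minimize this expectation, up to a
total error of $(\varepsilon/2)\cdot\LP^*$. By Lemma~\ref{lem:exchange}, the
resulting solution costs at most $(\alpha+\varepsilon)\cdot\LP^*$.

\end{document}
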